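\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,latexsym}
\def\CC{{\mathbb C}}
\def\DD{{\mathbb D}}
\def\NN{{\mathbb N}}
\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\ZZ{{\mathbb Z}}
\def\EE{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\HH{{\mathcal H}}
\def\FF{{\mathcal F}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newcommand{\boite}{\mbox{}\hfill\rule{2mm}{2mm}\medskip}

\title{Almost everywhere convergence of Carleman's formulas and a
Carleson--Hunt theorem for self-maps of the disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the maximal operator $\sup_n|{\bf P}_+(\bar s^{\,n}h)|$, where
${\bf P}_+$ is the Riesz projection, is bounded on $L^p$ of the circle for
$1<p<\infty$ and for every holomorphic self-map $s$ of the disk, with a constant
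independent of $s$. The case $s(z)=z$ is the Carleson--Hunt theorem. We also
obtain Hunt's distributional inequality and an $r$-variation inequality, the
latter holding uniformly in $s$ exactly when $r>\max(p,p')$. As a consequence,
Carleman's formula recovers an $H^p$ function almost everywhere on the circle
from its trace on any set of positive measure, whatever the quenching function.
Likewise, the expansion of an $H^p$ function in powers of any nonconstant inner
function converges almost everywhere. The proof uses holomorphic martingales
and does not assume Carleson's theorem.

\medskip\noindent
{\bf Key-words:} Hardy spaces, Carleman formulas, bounded extremal problems,
Carleson operator, inner functions, holomorphic martingales.
\end{abstract}

\section{Introduction}
\label{intro}
Let $I$ be a subset of the unit circle $\TT$ such that both $I$ and
$J=\TT\setminus I$ have positive measure. A function $f$ in the Hardy space
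$H^1$ of the disk $\DD$ is determined by its trace on $I$, and Carleman's
formulas make this explicit. One picks a \emph{quenching function}, that is, a
bounded holomorphic $\varphi$ with $|\varphi|>1$ in $\DD$ and $|\varphi|=1$
a.e. on $J$, and one forms
\begin{equation}
\label{carleman}
f_n(z)=\frac{1}{2i\pi}\int_I\left(\frac{\varphi(\zeta)}{\varphi(z)}\right)^n
\frac{f(\zeta)}{\zeta-z}\,d\zeta,\qquad z\in\DD.
\end{equation}
Goluzin and Krylov \cite{GK} showed that $f_n\to f$ locally uniformly in $\DD$.
Patil \cite{Patil} obtained convergence in $H^p$ for $1<p<\infty$. For
refinements when $I$ is an arc see \cite{Bart,Zar}, and for a general account
see \cite{Aiz}.

The integral (\ref{carleman}) makes sense for arbitrary data $f\in L^2(I)$, and
it then solves an extremal problem. If $|\varphi|$ is constant on $I$, then $f_n$
is the best $H^2$ approximant to $f$ on $I$ under an $L^2$ constraint on $J$
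\cite{BL}. Baratchart, Leblond and Seyfert \cite{BLS} showed that pointwise
constraints on $J$ lead to formulas of the same kind.

In the identification problems behind \cite{BL,BLS}, the quantities of interest
are boundary values: $I$ is the set of measured frequencies and $J$ the set of
missing ones. This suggests two questions.
\begin{description}
\item[Recovery:] If $f\in H^p$ with $p>1$, does $f_n\to f$ a.e. on $\TT$?
\item[Approximation:] If $f\in L^p(I)$ with $p>1$, and $|\varphi|$ is constant
on $I$, does $f_n\to f$ a.e. on $I$?
\end{description}
When $I$ is an arc on which $|\varphi|$ is constant, a conformal map onto a strip
turns $\varphi^n$ into an exponential, and one meets the problem of convergence
of Fourier integrals solved by Carleson and Hunt \cite{Carleson,Hunt}. For a
general set $I$, the argument of $\varphi$ is the conjugate of a function which
is merely bounded and measurable. It need not be essentially bounded on any arc.

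We answer both questions in the affirmative. The answers follow from the
inequality
\begin{equation}
\label{main}
\Bigl\|\,\sup_{n\ge0}\bigl|{\bf P}_+(\bar s^{\,n}h)\bigr|\,\Bigr\|_{L^p(\TT)}
\le C_p\,\|h\|_{L^p(\TT)},\qquad 1<p<\infty,
\end{equation}
in which ${\bf P}_+$ is the Riesz projection, $s$ is \emph{any} holomorphic map
of $\DD$ into itself, and $C_p$ depends on $p$ only. Thus the Carleson--Hunt
theorem, which concerns the powers of the backward shift, holds for the powers
of every contractive co-analytic Toeplitz operator. If $s$ is inner and
nonconstant, (\ref{main}) gives the a.e. convergence of the Wold expansion of
$h\in H^p$ in powers of $s$. Such expansions underlie the generalized orthonormal
bases of system theory \cite{HVW}.

Carleson's theorem is known for several families of nonlinear phases. Polynomial
phases are treated in \cite{Lie,ZK}. The axiomatic theorem of \cite{BDJST} covers
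continuous phases whose oscillation on balls satisfies doubling conditions; the
argument of $s$ is in general not of this type. The closest earlier result known
to us is due to Mnatsakanyan \cite{Mna}, who replaces $s^n$ by the partial
products of a sequence of Blaschke factors with zeros in $\{|z|\le a\}$. He
bounds the $L^2$ norm of the maximal operator by $O(\sqrt{\log(1/(1-a))})$ as
$a\to1$, and shows that this order is attained. This gives (\ref{main}) in $L^2$
for a finite Blaschke product $s$, with a constant depending on its zeros. It
also shows that the powers in (\ref{main}) cannot be replaced by an arbitrary
increasing chain of inner functions.

We prove two stronger forms of (\ref{main}). One is Hunt's distributional
inequality, which yields convergence in Antonov's class
$L\log L\log\log\log L$ \cite{Antonov}. The other bounds the $r$-variation of
$s^n{\bf P}_+(\bar s^{\,n}h)$ in $L^p$. For $s(z)=z$ such a bound holds when $r>2$
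and $r>p'$, by a theorem of Oberlin, Seeger, Tao, Thiele and Wright \cite{OSTTW}.
The range in which it holds uniformly in $s$ turns out to be $r>\max(p,p')$.

Our method is to follow $s$ along Brownian motion, using the holomorphic
martingales of Varopoulos \cite{Var}. Conditionally on the past, the final value
of the phase then has a Cauchy law, whatever the regularity of $s$. From
\cite{Carleson,Hunt} we take the plan of selecting few frequencies by an energy
decrement and of applying an exponential estimate to each of them; recent
versions of this plan for the classical operator are \cite{DP,FK}. Our selection
is a stochastic form of matching pursuit \cite{MZ}. The new difficulty is that
the width of the Cauchy law, which plays the role of the scale, is not monotone
in time. We overcome it by examining the scale only at a controlled number of
stopping times, and by treating the selected exponentials exactly in between.
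The latter is possible because each of them is holomorphic or antiholomorphic.

Section \ref{notations} fixes notation and contains three lemmas on holomorphic
martingales. In section \ref{statements} we state the main inequalities, reduce
them to Wiener space, and show that the range of $r$ is sharp. The maximal
inequality is proved in section \ref{greedy} and the variational one in section
\ref{jumps}. Section \ref{applications} deals with Carleman's formulas and Wold
expansions.

\section{Notations and preliminaries}
\label{notations}
We write $\ell$ for normalized Lebesgue measure on $\TT$, $\chi_E$ for the
characteristic function of $E$, and $p'=p/(p-1)$. As in \cite{BLS},
$h_1\vee h_2$ is the function equal to $h_1$ on $I$ and to $h_2$ on $J$. For
$h\in L^1(\TT)$, we denote by ${\bf P}_+h$ both the Cauchy integral of $h$ in
$\DD$ and its nontangential limit, and we put ${\bf P}_-h=h-{\bf P}_+h$. The
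letters $C,c$ stand for positive constants that may change from line to line.
They are absolute unless a subscript shows a dependence. The $r$-variation of a
family $(a_\xi)$ indexed by $\Xi\subset\RR$ is
\[
V_r(a_\xi)=\sup\Bigl\{\Bigl(\sum_{i=1}^m|a_{\xi_i}-a_{\xi_{i-1}}|^r\Bigr)^{1/r};\
\xi_0<\dots<\xi_m\ \mbox{in}\ \Xi\Bigr\}.
\]

The probabilistic facts that we use can be found in \cite{Durrett,RY}. Let $B$ be
a complex Brownian motion started at a fixed point, and $(\FF_t)$ its augmented
filtration. For a stopping time $\theta$, we write $\EE_\theta$ and $\PP_\theta$
for expectation and probability given $\FF_\theta$. Every local martingale $U$ is
continuous and has a unique representation
\[
U_t=U_0+\int_0^t\alpha\,dB+\int_0^t\beta\,d\bar B.
\]
We call $U_t^+=\int_0^t\alpha\,dB$ its \emph{holomorphic part}. We say that $U$ is
holomorphic if $\beta=0$, and antiholomorphic if $\alpha=0$. By It\^o's formula,
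products and holomorphic functions of holomorphic local martingales are again
holomorphic.

Let $\HH_\theta$ be the space of final values of $L^2$-bounded holomorphic
martingales that vanish up to time $\theta$. Then $\HH_\theta\subset\HH_0$ and
\begin{equation}
\label{dec}
L^2(\PP)=\HH_\theta\oplus L^2(\FF_\theta)\oplus\overline{\HH_\theta}.
\end{equation}
Each summand is stable under multiplication by bounded $\FF_\theta$-measurable
variables, so orthogonality also holds conditionally on $\FF_\theta$.

By a \emph{phase} with lifetime $\tau$, where $\tau$ is a finite positive stopping
time, we mean a continuous adapted process $Z_t=X_t+iY_t$, constant for
$t\ge\tau$, such that
\begin{itemize}
\item $Y_t>0$ for $t<\tau$, and $Y_\tau=0$;
\item $e^{i\xi Z_t}$ is a holomorphic martingale for every $\xi\ge0$.
\end{itemize}
Given a phase, put $X=Z_\tau$ and $e_\xi=e^{i\xi X}$ for $\xi\in\RR$. Then
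\begin{equation}
\label{kappa}
\kappa_t(\xi):=\EE_te_\xi=e^{i\xi X_t-|\xi|Y_t}.
\end{equation}
This martingale is holomorphic for $\xi\ge0$ and antiholomorphic for $\xi\le0$.
By (\ref{kappa}), the law of $X$ given $\FF_\theta$ is the Cauchy law, that is,
harmonic measure of the upper half-plane at $Z_\theta$.

We have $e_\xi\HH_\theta\subset\HH_\theta$ for $\xi\ge0$, so the spaces
$e_\xi\HH_\theta$ decrease as $\xi$ increases. Let $S^\theta_\xi$ be the
orthogonal projection onto $e_\xi\HH_\theta$, and put $S_\xi=S_\xi^0$. If
$f\in L^2(\FF_\tau)$ and $\theta\le\tau$, then
\begin{equation}
\label{Sformula}
S^\theta_\xi f=e_\xi\bigl(M^+_\tau(\xi)-M^+_\theta(\xi)\bigr),
\qquad\mbox{where}\quad M_t(\xi)=\EE_t(f\bar e_\xi).
\end{equation}

The first lemma is a form of the John--Nirenberg inequality.
\begin{lemma}
\label{JN}
Let $U$ be a local martingale, $\theta$ a finite stopping time, and $b,x>0$.
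Consider the event that, for some $t\ge\theta$,
\[
\sup_{\theta\le v\le t}|U_v-U_\theta|\le b\quad\mbox{and}\quad
|U_t^+-U_\theta^+|>xb.
\]
Its probability given $\FF_\theta$ is at most $4^{-\lfloor x/4\rfloor}$.
\end{lemma}
{\sl Proof.}
We may stop $U$ when $|U-U_\theta|$ first reaches $2b$ after $\theta$. By
(\ref{dec}), we then have $\EE_\sigma|U^+_\infty-U^+_\sigma|^2\le4b^2$ for every
stopping time $\sigma\ge\theta$. By Doob's inequality, the conditional probability
that $U^+$ moves by $4b$ after $\sigma$ is at most $1/4$. Since $U^+$ is
continuous, the event requires $\lfloor x/4\rfloor$ successive moves of this size.
\boite

In the next two lemmas, $\theta\le\tau$ is a stopping time, $W\ge3$, and the
assertions hold on $\{\theta<\tau\}$. We put
\[
\Gamma=\{|X-X_\theta|\le WY_\theta\},\qquad w=|X-Z_\theta|/Y_\theta.
\]
\begin{lemma}
\label{excursion}
We have $\EE_\theta(w\chi_\Gamma)\le C\log W$ and
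\[
\PP_\theta\Bigl(\sup_{t\ge\theta}|Z_t-Z_\theta|>WY_\theta\Bigr)\le 2/W.
\]
\end{lemma}
{\sl Proof.}
The expectation equals $\pi^{-1}\int_{-W}^W(1+u^2)^{-1/2}du$. Next, put
$d=(W-1)Y_\theta$. The martingale $\PP_t(|X-X_\theta|\ge d)$, $t\ge\theta$, starts
below $2/(\pi(W-1))$. It is at least $1/2$ whenever $|Z_t-X_\theta|\ge d$, since
the interval of radius $d$ about $X_\theta$ is then seen from $Z_t$ under an angle
at most $\pi/2$. Doob's inequality completes the proof.
\boite

\begin{lemma}
\label{planch}
Let $a<b$, $g\in L^2(\PP)$, $k=S^\theta_ag-S^\theta_bg$ and $x=(b-a)Y_\theta$. Then
\begin{align}
\EE_\theta(|k|^2\chi_\Gamma)&\le Wx\,\EE_\theta|k|^2,\label{pl2}\\
\EE_\theta(|k|\chi_\Gamma)&\le C\log W\,\bigl(x\,\EE_\theta|k|^2\bigr)^{1/2}.
\label{pl1}
\end{align}
\end{lemma}
{\sl Proof.}
If $u\ge b-a$, then $e_uk\in e_b\HH_\theta$, and $k$ is orthogonal to this space.
Hence $\EE_\theta(e_u|k|^2)=0$ for $|u|\ge b-a$. The positive measure
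$A\mapsto\EE_\theta(|k|^2\chi_{\{X\in A\}})$ on $\RR$ therefore has Fourier
transform supported in $[a-b,b-a]$. By Fourier inversion it has a density bounded
by $\pi^{-1}(b-a)\EE_\theta|k|^2$. This gives (\ref{pl2}), and also
\[
\EE_\theta(w^{-1}|k|^2\chi_\Gamma)\le Cx\log W\;\EE_\theta|k|^2.
\]
The Schwarz inequality and Lemma \ref{excursion} now yield (\ref{pl1}).
\boite

\section{The maximal and variational inequalities}
\label{statements}
Let $s:\DD\to\DD$ be holomorphic and not identically zero. A countable set
$\Xi\subset[0,\infty)$ is \emph{admissible} if $\Xi\subset\NN$, or if $s$ has no
zeros. In the latter case $s^\xi$ is defined by a fixed branch of $\log s$. We put
\[
{\bf T}_\xi h={\bf P}_+\bigl(\overline{s^\xi}\,h\bigr),\qquad
{\bf T}_*h=\sup_{\xi\in\Xi}|{\bf T}_\xi h|.
\]
Finally, let $\Psi(y)=y^{-1}\log(e/y)$ for $0<y\le1$ and $\Psi(y)=e^{-cy}$ for
$y>1$, where $c>0$ is a suitable absolute constant.

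\begin{theorem}
\label{circle}
The following hold for every such $s$ and every admissible $\Xi$, with constants
independent of $s$ and $\Xi$.
\begin{itemize}
\item[(i)] If $|h|\le1$ and $y>0$, then
$\ell(\{{\bf T}_*h>y\})\le C\,\Psi(y)\,\|h\|_{L^1(\TT)}$.
\item[(ii)] If $1<p<\infty$, then
$\|{\bf T}_*h\|_{L^p(\TT)}\le C_p\|h\|_{L^p(\TT)}$.
\item[(iii)] If $1<p<\infty$ and $\max(p,p')<r<\infty$, then
\[
\|V_r(s^\xi\,{\bf T}_\xi h)\|_{L^p(\TT)}\le C_{p,r}\|h\|_{L^p(\TT)}.
\]
\end{itemize}
\end{theorem}
We deduce this from its counterpart on Wiener space, which is proved in sections
\ref{greedy} and \ref{jumps}.
\begin{theorem}
\label{wiener}
Let $Z$ be a phase with lifetime $\tau$, let $\Xi\subset\RR$ be finite, and let $f$
be bounded and $\FF_\tau$-measurable. Put $S_*f=\max_{\xi\in\Xi}|S_\xi f|$. The
following hold with constants independent of $Z$ and $\Xi$.
\begin{itemize}
\item[(i)] If $|f|\le1$ and $y>0$, then $\PP(S_*f>y)\le C\,\Psi(y)\,\|f\|_1$.
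\item[(ii)] If $1<p<\infty$, then $\|S_*f\|_p\le C_p\|f\|_p$.
\item[(iii)] If $1<p<\infty$ and $\max(p,p')<r<\infty$, then
$\|V_r(S_\xi f)\|_p\le C_{p,r}\|f\|_p$.
\end{itemize}
\end{theorem}
{\sl Proof of Theorem \ref{circle}.}
By monotone convergence and density we may take $\Xi$ finite and $h$ bounded.
Start $B$ at a point $z_0$ with $|z_0|\le1/2$ and $s(z_0)\ne0$. Let $\tau_0$ be the
exit time from $\DD$, and put $\zeta_0=B_{\tau_0}$. The law of $\zeta_0$ has a
density between $1/3$ and $3$ with respect to $\ell$.

Almost surely, the path $s(B_t)$ is continuous on $[0,\tau_0]$ and does not vanish,
because $B$ avoids the zeros of $s$ and $s\neq0$ a.e. on $\TT$. Let
$Z_t=-i\log s(B_t)$ be a continuous determination, using the fixed branch if $s$
has no zeros. After $\tau_0$, put $Z_t=Z_{\tau_0}+B_t-B_{\tau_0}$ until the first
time $\tau\ge\tau_0$ at which this is real, and stop there. By It\^o's formula $Z$
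is a phase. For $\xi\in\Xi$ we have $\EE_{\tau_0}e_\xi=s^\xi(\zeta_0)$.

Take $f=(\zeta_0-z_0)h(\zeta_0)$, and fix $\xi\in\Xi$. Up to time $\tau_0$, the
martingale $M_t(\xi)$ is the Poisson integral of
$q=(\zeta-z_0)\overline{s^\xi}h$ evaluated at $B_t$. After $\tau_0$ it equals
$f\kappa_t(-\xi)$, whose increments are antiholomorphic. Hence
\begin{equation}
\label{transfer}
M^+_\tau(\xi)={\bf P}_+q(\zeta_0)-{\bf P}_+q(z_0)
=(\zeta_0-z_0)\,{\bf T}_\xi h(\zeta_0),
\end{equation}
the last equality because ${\bf P}_+q-(z-z_0){\bf T}_\xi h$ is constant. By
(\ref{Sformula}),
\[
|S_\xi f|=|\zeta_0-z_0|\,|{\bf T}_\xi h(\zeta_0)|,\qquad
\EE_{\tau_0}S_\xi f=(\zeta_0-z_0)\,(s^\xi\,{\bf T}_\xi h)(\zeta_0).
\]
Since $1/2\le|\zeta_0-z_0|\le3/2$, the first identity transfers (i) and (ii) from
Theorem \ref{wiener}, after a change of constants. The second transfers (iii), by
the conditional Jensen inequality.
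\boite

\begin{proposition}
\label{sharp}
Let $1<p<\infty$ and $1\le r\le\max(p,p')$. Then the inequality in
Theorem \ref{circle}-(iii), with $\Xi=\NN$, does not hold with a constant
independent of $s$.
\end{proposition}
{\sl Proof.}
Suppose $r\le p$. Take $h=1$ and $s(z)=\exp\bigl(-\frac1m\frac{1+z}{1-z}\bigr)$. At
the point $e^{i\vartheta}$, with $u=\cot(\vartheta/2)$, we have
$s^n{\bf T}_nh=e^{-(1+iu)n/m}$. As $m\to\infty$, the lower limit of the
$r$-variation of this sequence is at least the $r$-variation of $e^{-(1+iu)\xi}$
on $0\le\xi\le1$. The latter is at least $e^{-1}\lfloor|u|/\pi\rfloor^{1/r}$, which
is not in $L^p(\TT)$. We conclude by Fatou's lemma.

For $r\le p'$ we use the example of \cite{OSTTW}. Take $s(z)=z$, and let $h$ be the
de la Vall\'ee Poussin kernel whose Fourier coefficients equal $1$ on $[-m,m]$, so
that $\|h\|_{L^p(\TT)}\le Cm^{1/p'}$. For $2\pi/m\le\vartheta\le1$, the sum of
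$e^{ik\vartheta}$ over $\lfloor\pi/\vartheta\rfloor$ consecutive integers $k$ has
modulus at least $1/\vartheta$. So the $r$-variation at $e^{i\vartheta}$ is at
least $\vartheta^{-1}(m\vartheta/2\pi)^{1/p'}$, and its $L^p$ norm exceeds
$c_p\,m^{1/p'}(\log m)^{1/p}$ for large $m$.
\boite

\section{Greedy selection of frequencies}
\label{greedy}
In this section and the next, $Z$, $\Xi$ and $f$ are as in Theorem \ref{wiener},
with $|f|\le1$, and $M_t(\xi)$ is given by (\ref{Sformula}). We fix $\delta>0$ and
$K\ge\max(3,1/\delta)$, and for $j\ge0$ we set
\[
\delta_j=2^{-j}\delta,\qquad W_j=8^jK,\qquad L_j=\log W_j.
\]
Note that $1/W_j\le\delta_j$.

\medskip
For each $j$ we run the following procedure, whose output is said to be of
\emph{level} $j$. Start from $g_0=f$ and $\sigma_0=0$. Given $g_{n-1}$, let
$\sigma_n$ be the first time $t\in[\sigma_{n-1},\tau)$ at which
\[
\max_{\xi\in\Xi}|\EE_t(g_{n-1}\bar e_\xi)|\ge\delta_j.
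\]
If there is none, put $\sigma_n=\tau$ and $g_n=g_{n-1}$. Otherwise we call $n$ a
\emph{step}. We then let $\lambda_n$ be the least maximizing $\xi$, we let $c_n$ have
modulus $\delta_j$ and the argument of $\EE_{\sigma_n}(g_{n-1}\bar e_{\lambda_n})$,
and we put $g_n=g_{n-1}-c_ne_{\lambda_n}$. Several steps may occur at the same
time. Sums over $n$ always run over the steps of the level under consideration.

At a step,
\begin{equation}
\label{decrement}
\EE_{\sigma_n}|g_n|^2=\EE_{\sigma_n}|g_{n-1}|^2
-2\delta_j|\EE_{\sigma_n}(g_{n-1}\bar e_{\lambda_n})|+\delta_j^2
\le\EE_{\sigma_n}|g_{n-1}|^2-\delta_j^2.
\end{equation}
So the number $\nu_j$ of steps of level $j$ satisfies
\begin{equation}
\label{count}
\EE\,\nu_j\le\delta_j^{-2}\|f\|_2^2.
\end{equation}
For $\xi\in\Xi$, define
\begin{align*}
R^j_t(\xi)&=M_t(\xi)-\sum_{\sigma_n\le t}c_n\,\kappa_t(\lambda_n-\xi),\\
U^j_t(\xi)&=M_t(\xi)-\sum_{\sigma_n\le t}
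c_n\,(\kappa_t-\kappa_{\sigma_n})(\lambda_n-\xi),\\
Q^j_t(\xi)&=\sum_{\sigma_n\le t,\ \lambda_n>\xi}
c_n\,(\kappa_t-\kappa_{\sigma_n})(\lambda_n-\xi).
\end{align*}
By construction,
\begin{equation}
\label{small}
|R_t^j(\xi)|<\delta_j\qquad\mbox{for }t<\tau,\ \xi\in\Xi.
\end{equation}
The process $U^j(\xi)$ is $R^j(\xi)$ with its jumps removed. It is a local
martingale, and by the remark following (\ref{kappa}) its holomorphic part is
\begin{equation}
\label{holpart}
A^j_t(\xi):=M_t^+(\xi)-Q_t^j(\xi).
\end{equation}

\medskip
Let $\Lambda^j_t\subset\Xi$ be the set of frequencies selected up to time $t$,
inclusive, at levels $0,\dots,j$. A \emph{window} of level $j$ is a pair
$(\theta,\omega)$ consisting of a time $\theta<\tau$ and an interval $\omega$, of
one of two kinds.
\begin{itemize}
\item Each step $n$ of level at most $j$ gives the window with $\theta=\sigma_n$ and
$\omega=\{\xi\in\RR;\ |\xi-\lambda_n|Y_{\sigma_n}\le L_j\}$.
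\item Each pair $a<b$ in $\Xi$ gives the window with $\omega=[a,b]$ and $\theta$ the
first time $t<\tau$, if any, at which $a$ and $b$ are consecutive elements of
$\Lambda_t^j$ and $(b-a)Y_t\le2L_j$.
\end{itemize}
In both cases $\omega$ has length at most $2L_j/Y_\theta$. Inserting a point in a
finite set creates at most two consecutive pairs, so there are at most
$3(\nu_0+\dots+\nu_j)$ windows of level $j$. By (\ref{count}), their expected number
is at most $4\delta_j^{-2}\|f\|_2^2$. The possible windows are indexed by a
deterministic countable set. For each index, $\theta$ is a stopping time (set
equal to $\tau$ if the window does not occur) and $\omega$ is
$\FF_\theta$-measurable.

For $\xi\in\Xi$, let $\rho_j(\xi)$ be the earliest time of a window of level $j$
containing $\xi$, or $\tau$ if there is none. This is a stopping time, and
\[
\rho_j(\xi)\le\rho_{j-1}(\xi),\qquad j\ge1.
\]
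Indeed, windows of the first kind grow with $j$. If $(\theta,[a,b])$ is of the
second kind and of level $j-1$, then $\Lambda^j_\theta$ cuts $[a,b]$ into intervals
each of which gives a window of level $j$ by time $\theta$. We put
\[
E_j(\xi)=A^j_{\rho_j(\xi)}(\xi).
\]

\medskip
We now single out a good event. Cut each window $(\theta,\omega)$ of level $j\ge1$,
from left to right, into intervals of length $W_j^{-5}/Y_\theta$, the last one
possibly shorter. In each of them that meets $\Xi$, pick the least point of $\Xi$.
These points form the \emph{net} of the window. There are at most
$2L_jW_j^5+1\le W_j^6$ of them.

Let $G$ be the event that, for all $j\ge0$, we have $\nu_j\le W_j$ and every window
$(\theta,\omega)$ of level $j$ has the following properties.
\begin{itemize}
\item[(G1)] $|Z_t-Z_\theta|\le W_jY_\theta$ for all $t\ge\theta$.
\item[(G2)] $|S^\theta_\xi f-S^\theta_\eta f|\le W_j(|\xi-\eta|Y_\theta)^{1/2}$ for
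all $\xi,\eta\in\Xi$.
\item[(G3)] If $j\ge1$, then for each $\eta$ in the net and each $t\ge\theta$,
\[
\sup_{\theta\le v\le t}|U^{j-1}_v(\eta)-U^{j-1}_\theta(\eta)|\le17\delta_j
\ \Longrightarrow\
|A^{j-1}_t(\eta)-A^{j-1}_\theta(\eta)|\le408\,\delta_jL_j.
\]
\end{itemize}

\begin{proposition}
\label{chain}
We have $\PP(G^c)\le C\delta^{-2}K^{-1}\|f\|_2^2$. There is an absolute constant
$C_1\ge1$ such that, almost surely on $G$,
\[
\max_{\xi\in\Xi}|E_0(\xi)|\le C_1\,\delta\log K.
\]
\end{proposition}
The proof rests on two lemmas. The first describes what happens before
$\rho_j(\xi)$, and the second what happens between $\rho_j(\xi)$ and
$\rho_{j-1}(\xi)$.

\begin{lemma}
\label{before}
On $G$, let $\xi\in\Xi$ and $t<\rho_j(\xi)$. Then $|U^j_t(\xi)|\le2\delta_j$ and, if
$j\ge1$,
\[
|Q^j_t(\xi)-Q^{j-1}_t(\xi)|\le6\delta_j.
\]
\end{lemma}
{\sl Proof.}
Let $i\le j$. There are at most $W_j$ steps of level $i$. For those with
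$\sigma_n\le t$, the point $\xi$ lies outside the corresponding window of level $j$,
so $|\kappa_{\sigma_n}(\lambda_n-\xi)|\le1/W_j$. Taking $i=j$ and using
(\ref{small}) gives the first assertion.

Next, $\xi\notin\Lambda^j_t$. If $\xi$ lies between consecutive points $a<b$ of
$\Lambda_t^j$, then $(b-a)Y_t>2L_j$. Hence, on at least one side of $\xi$, every
$\lambda\in\Lambda^j_t$ satisfies $|\kappa_t(\lambda-\xi)|\le1/W_j$. If this holds on
the right, then $|Q^i_t(\xi)|\le2\delta_i$ for all $i\le j$. If it holds on the
left, the identity
\[
M_t(\xi)-Q^i_t(\xi)=R^i_t(\xi)
+\sum_{\sigma_n\le t,\ \lambda_n<\xi}c_n\kappa_t(\lambda_n-\xi)
+\sum_{\sigma_n\le t,\ \lambda_n>\xi}c_n\kappa_{\sigma_n}(\lambda_n-\xi)
\]
shows that $|M_t(\xi)-Q^i_t(\xi)|\le2\delta_i$ for all $i\le j$. In either case we
conclude by comparing $i=j$ with $i=j-1$.
\boite

\begin{lemma}
\label{between}
On $G$, let $j\ge1$, $\xi\in\Xi$, $\theta=\rho_j(\xi)$ and
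$\theta'=\rho_{j-1}(\xi)$. Then
\[
|A^{j-1}_{\theta'}(\xi)-A^{j-1}_\theta(\xi)|\le C\delta_jL_j.
\]
\end{lemma}
{\sl Proof.}
We may assume $\theta<\theta'$. Then $\xi$ lies in a window of level $j$ with time
$\theta$. Write $W=W_j$, and choose $\eta$ in the net of this window with
$d:=|\xi-\eta|\le W^{-5}/Y_\theta$. By (G1),
\begin{equation}
\label{close}
d\,Y_t\le d\,|Z_t-X|\le2W^{-4},\qquad t\ge\theta.
\end{equation}
For a process $F$ depending on the frequency, and for $t\ge\theta$, put
\[
\Delta_tF=\bigl|e_\xi(F_t-F_\theta)(\xi)-e_\eta(F_t-F_\theta)(\eta)\bigr|.
\]

We first estimate $\Delta_tM$. We have
$e_\xi M_t(\xi)=e^{i\xi(X-X_t)}\EE_t(fe^{-i\xi(X-X_t)})$, and (\ref{kappa}) gives
$\EE_t|1-e^{id(X-X_t)}|^2\le2dY_t$. Since $|f|\le1$, it follows that
\[
|e_\xi M_t(\xi)-e_\eta M_t(\eta)|\le d|X-X_t|+(2dY_t)^{1/2}\le4W^{-2}.
\]
Hence $\Delta_tM\le8\delta_j$.

Next, the function
\[
u\mapsto e_u\kappa_t(\lambda-u)
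=e_\lambda\exp\bigl(i(\lambda-u)(X_t-X)-|\lambda-u|Y_t\bigr)
\]
is Lipschitz with constant $|Z_t-X|$. Each step of level $j-1$ with $\sigma_n\le t$
contributes to $e_u(U^{j-1}_t-U^{j-1}_\theta)(u)$ the term
\[
-c_ne_u\,(\kappa_t-\kappa_{\max(\theta,\sigma_n)})(\lambda_n-u).
\]
By (\ref{close}), its values at $\xi$ and $\eta$ differ by at most
$8\delta_jW^{-4}$. The term vanishes at $u=\lambda_n$, so the same bound holds after
multiplying it by $\chi_{\{u<\lambda_n\}}$. There are at most $W$ such steps, whence
\[
\Delta_tU^{j-1}\le9\delta_j,\qquad \Delta_tQ^{j-1}\le\delta_j.
\]

Finally, $e_u(M^+_{\theta'}-M^+_\theta)(u)=S^\theta_uf-S^{\theta'}_uf$ by
(\ref{Sformula}). Either $\theta'$ is the time of a window of level $j-1$, or
$\theta'=\tau$ and $S_u^{\theta'}f=0$. So (G2) and (\ref{close}) give
$\Delta_{\theta'}M^+\le2W(2W^{-4})^{1/2}\le3\delta_j$. By (\ref{holpart}),
\begin{equation}
\label{DA}
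\Delta_{\theta'}A^{j-1}\le4\delta_j.
\end{equation}

By Lemma \ref{before} at level $j-1$ and by continuity,
$|U^{j-1}_t(\xi)-U^{j-1}_\theta(\xi)|\le8\delta_j$ for $t\in[\theta,\theta']$.
Therefore $|U^{j-1}_t(\eta)-U^{j-1}_\theta(\eta)|\le17\delta_j$ on this interval.
Now (G3) and (\ref{DA}) complete the proof.
\boite

{\sl Proof of Proposition \ref{chain}.}
Consider a window $(\theta,\omega)$ of level $j$, write $W=W_j$, and condition on
$\FF_\theta$. By Lemma \ref{excursion}, (G1) fails with probability at most $2/W$.

For (G2), let $\xi_0<\xi_1<\dots$ be the points of $\Xi$ and put
\[
k_i=S^\theta_{\xi_{i-1}}f-S^\theta_{\xi_i}f,\qquad
D=\sum_i\frac{|k_i|^2}{(\xi_i-\xi_{i-1})Y_\theta}.
\]
By (\ref{pl2}) and Bessel's inequality,
$\EE_\theta(D\chi_\Gamma)\le W\,\EE_\theta|f|^2\le W$. By the Schwarz inequality,
$D\le W^2$ implies (G2). As (G1) implies $\Gamma$, we see that (G2) fails with
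probability at most $3/W$.

For (G3), apply Lemma \ref{JN} with $b=17\delta_j$ and $x=24L_j$ to each point of
the net. The probability of failure is at most $W^6\cdot4W^{-8}$.

We sum over the windows, and bound $\PP(\nu_j>W_j)$ by means of (\ref{count}). This
gives
\[
\PP(G^c)\le C\sum_{j\ge0}\frac{\|f\|_2^2}{\delta_j^2W_j}
\le\frac{C\|f\|_2^2}{\delta^2K}.
\]

Now let $\xi\in\Xi$, and omit it from the notation. By (\ref{holpart}),
\[
E_{j-1}-E_j=\bigl(A^{j-1}_{\rho_{j-1}}-A^{j-1}_{\rho_j}\bigr)
+\bigl(Q^j_{\rho_j}-Q^{j-1}_{\rho_j}\bigr).
\]
The processes $Q^j$ are continuous and vanish at time $0$. So Lemmas \ref{before}
and \ref{between} give $|E_{j-1}-E_j|\le C\delta_jL_j$ on $G$. Moreover,
$|U^j_t-U^j_0|\le4\delta_j$ on $[0,\rho_j]$ by Lemma \ref{before}. Lemma \ref{JN}
then shows that $E_j\chi_G\to0$ in probability as $j\to\infty$. Hence, almost surely
on $G$,
\[
|E_0|\le C\sum_{j\ge1}2^{-j}\delta\,(\log K+j\log8)\le C_1\delta\log K.
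\]
\boite

{\sl Proof of Theorem \ref{wiener}, (i) and (ii).}
Put $f^*=\sup_t\EE_t|f|$. On $\{f^*<\delta\}$ there is no step of level $0$, so
$\rho_0=\tau$, $Q^0=0$ and $|E_0(\xi)|=|S_\xi f|$. Thus
\begin{equation}
\label{nostep}
S_*f\le C_1\delta\log K\qquad\mbox{on }G\cap\{f^*<\delta\}.
\end{equation}
Since $\|f\|_2^2\le\|f\|_1$, Proposition \ref{chain} gives
\[
\PP(S_*f>C_1\delta\log K)\le\PP(f^*\ge\delta)+C\delta^{-2}K^{-1}\|f\|_1.
\]
The first term on the right is at most $\|f\|_1/\delta$, and it vanishes if
$\delta>1$.

For $y\le1$, take $\delta=cy/\log(e/y)$ and $K=3/\delta$, with $c$ so small that
$C_1\delta\log K\le y$. For $y\ge2C_1\log3$, take $\delta=2$ and $K=e^{y/(2C_1)}$.
The remaining values of $y$ follow from the case $y=1$. This proves (i).

In particular, the sublinear operator $S_*$ is of restricted weak type $(p,p)$ for
all $1<p<\infty$. Assertion (ii) follows from the Marcinkiewicz theorem in the form
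of Stein and Weiss \cite[ch. 4]{BS}: restricted weak type at two exponents implies
strong type at every exponent strictly between them.
\boite

\section{Counting the jumps}
\label{jumps}
For $\varepsilon>0$, let $N_\varepsilon$ be the largest $m$ for which there are
points $\xi_1<\eta_1\le\xi_2<\dots\le\xi_m<\eta_m$ in $\Xi$ with
$|S_{\eta_i}f-S_{\xi_i}f|>\varepsilon$ for all $i$.
\begin{proposition}
\label{jump}
If $\varepsilon=4C_1\delta\log K$, then
$\EE(\chi_GN_\varepsilon)\le C\delta^{-2}\|f\|_2^2\log K$.
\end{proposition}
Only level $0$ is involved from now on, and we drop the index $0$ from
$\rho_0,\nu_0,\Lambda^0$ and $R^0$. For a stopping time $\theta\le\tau$, put
\[
g^\theta=f-\sum_{\sigma_n\le\theta}c_ne_{\lambda_n}.
\]
Since $\{\sigma_n\le\theta\}\in\FF_{\sigma_n}$, inequality (\ref{decrement}) and
Fatou's lemma give $\|g^\theta\|_2\le\|f\|_2$. Also
$\EE_\theta(g^\theta\bar e_\xi)=R_\theta(\xi)$.

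Call two consecutive points $\xi<\eta$ of $\Xi$ \emph{linked} if
\begin{itemize}
\item $\rho(\xi)$ and $\rho(\eta)$ have a common value $\rho$,
\item $\lfloor\xi Y_\rho\rfloor=\lfloor\eta Y_\rho\rfloor$,
\item neither $\xi$ nor $\eta$ belongs to $\Lambda_\rho$.
\end{itemize}
The unlinked pairs cut $\Xi$ into \emph{blocks}. To count them, mark the selected
frequencies, the endpoints of each window $(\theta,\omega)$, and the points of
$\omega\cap Y_\theta^{-1}\ZZ$. At most $C\nu\log K$ points are marked, and a
consecutive pair $\xi<\eta$ is linked unless $[\xi,\eta]$ contains one of them.
Therefore
\begin{equation}
\label{blocks}
\mbox{the number of unlinked pairs is at most }C\nu\log K.
\end{equation}
The same bound holds for the number of blocks on which $\rho<\tau$, since there is
no such block when $\nu=0$.

For $a<b$ in $\Xi$, let $\Omega_{ab}$ be the event that $\Xi\cap[a,b]$ is a block and
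$\rho(a)<\tau$. It belongs to $\FF_{\rho(a)}$. The main point is the following
Bessel inequality.
\begin{lemma}
\label{bessel}
For $a<b$ in $\Xi$, and with $\rho=\rho(a)$, put
\[
H_{ab}=\chi_{\Omega_{ab}}
\bigl((b-a)Y_\rho\;\EE_\rho|S^\rho_ag^\rho-S^\rho_bg^\rho|^2\bigr)^{1/2}.
\]
Then $\EE\sum_{a<b}H_{ab}\le C\delta^{-1}\|f\|_2^2\log K$.
\end{lemma}
{\sl Proof.}
Fix $a<b$ and work on $\Omega_{ab}$, where $x=(b-a)Y_\rho$ lies in $(0,1)$. Put
\[
k=S^\rho_ag^\rho-S^\rho_bg^\rho,\qquad v=e_b-\kappa_\rho(b-a)\,e_a.
\]
Then $k$ is the projection of $g^\rho$ onto $e_a\HH_\rho\ominus e_b\HH_\rho$, and $v$
belongs to this space. Moreover $\EE_\rho|v|^2=1-e^{-2x}$, and by (\ref{small})
\[
|\EE_\rho(k\bar v)|=|\EE_\rho(g^\rho\bar v)|\le|R_\rho(b)|+|R_\rho(a)|\le2\delta.
\]
Define $k_{ab}=k-v\,\EE_\rho(k\bar v)/\EE_\rho|v|^2$ on $\Omega_{ab}$, and $k_{ab}=0$
elsewhere. On $\Omega_{ab}$ we have
\[
H_{ab}^2\le\EE_\rho|k_{ab}|^2+\frac{4\delta^2x}{1-e^{-2x}}
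\le\EE_\rho|k_{ab}|^2+5\delta^2,
\]
and consequently
\begin{equation}
\label{Hab}
H_{ab}\le\delta^{-1}\EE_\rho|k_{ab}|^2+3\delta\,\chi_{\Omega_{ab}}.
\end{equation}

The variable $k_{ab}$ lies in $e_a\HH_\rho$, so it is conditionally orthogonal to
$e_a$. Being conditionally orthogonal to $v$, it is so to $e_b$ as well. It is also
orthogonal to $e_b\HH_\rho$. By (\ref{dec}),
\begin{equation}
\label{model}
k_{ab}\in e_a\HH_\rho\cap e_b\overline{\HH_\rho}.
\end{equation}
Hence $k_{ab}$ is conditionally orthogonal to $e_\lambda$ whenever $\lambda\le a$ or
$\lambda\ge b$. On $\Omega_{ab}$, no point of $\Lambda_\rho$ lies in $[a,b]$. It
follows that
\[
\|k_{ab}\|_2^2=\EE(g^\rho\,\overline{k_{ab}})=\EE(f\,\overline{k_{ab}}).
\]

The $k_{ab}$ are pairwise orthogonal. Indeed, if two distinct intervals $[a,b]$ and
$[a',b']$ meet, then $\Omega_{ab}$ and $\Omega_{a'b'}$ are disjoint. If $b<a'$, then
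(\ref{model}) gives $k_{ab}\in e_b\overline{\HH_0}$ and $k_{a'b'}\in e_b\HH_0$.
Therefore $\sum\|k_{ab}\|_2^2\le\|f\|_2^2$. It remains to sum (\ref{Hab}), using the
bound on the number of blocks and (\ref{count}).
\boite

{\sl Proof of Proposition \ref{jump}.}
For any $\lambda$ and any stopping time $\theta\le\tau$, we have
\[
S^\theta_\xi e_\lambda=\chi_{\{\lambda>\xi\}}
\bigl(e_\lambda-e_\xi\kappa_\theta(\lambda-\xi)\bigr).
\]
Let $\rho=\rho(\xi)$. By (\ref{Sformula}) and (\ref{holpart}),
$S_\xi f=S^\rho_\xi f+e_\xi Q^0_\rho(\xi)+e_\xi E_0(\xi)$. Writing $f$ in terms of
$g^\rho$, we obtain
\begin{equation}
\label{approx}
S_\xi f=\Sigma(\xi)+e_\xi E_0(\xi),\qquad
\Sigma(\xi)=S^\rho_\xi g^\rho+\sum_{\sigma_n\le\rho}\psi_n(\xi),
\end{equation}
where
\[
\psi_n(\xi)=\chi_{\{\lambda_n>\xi\}}\,c_ne_{\lambda_n}
\bigl(1-e^{i(\lambda_n-\xi)(Z_{\sigma_n}-X)}\bigr).
\]
Let ${\mathcal V}$ be the sum of $|\Sigma(\xi)-\Sigma(\eta)|$ over all linked pairs.
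Since $\rho$ is constant on each block, we may estimate the two parts of $\Sigma$
separately.

The total variation of $\psi_n$ on $\RR$ is $\delta|Z_{\sigma_n}-X|/Y_{\sigma_n}$.
By (G1), Lemma \ref{excursion} and (\ref{count}), the $\psi_n$ contribute at most
\[
C\delta\log K\;\EE\,\nu\le C\delta^{-1}\|f\|_2^2\log K
\]
to $\EE(\chi_G{\mathcal V})$.

The term $S^\rho_\xi g^\rho$ vanishes when $\rho=\tau$. On $\Omega_{ab}\cap G$, the
time $\rho=\rho(a)$ is that of a window, so $|X-X_\rho|\le KY_\rho$ by (G1). Apply
(\ref{pl1}) with $W=K$ to each consecutive pair in $\Xi\cap[a,b]$. The
corresponding differences are conditionally orthogonal. By the Schwarz inequality,
this block therefore contributes at most $C\log K\;\EE H_{ab}$. With Lemma
\ref{bessel} we get
\[
\EE(\chi_G{\mathcal V})\le C\delta^{-1}\|f\|_2^2(\log K)^2.
\]

On $G$ we have $|E_0|\le\varepsilon/4$. By (\ref{approx}), a jump of $S_\xi f$ larger
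than $\varepsilon$ either contains an unlinked pair, or lies within a block and is a
jump of $\Sigma$ larger than $\varepsilon/2$. So (\ref{blocks}) gives
$N_\varepsilon\le C\nu\log K+2{\mathcal V}/\varepsilon$ on $G$, and the result
follows.
\boite

{\sl Proof of Theorem \ref{wiener}-(iii).}
Fix $r>2$ and assume $|f|\le1$. For $m\ge0$, apply what precedes with
$(2^{-m}\delta,8^mK)$ in place of $(\delta,K)$. This gives events $G_m$ and numbers
\[
\varepsilon_m=4C_12^{-m}\delta\log(8^mK),
\]
with $\varepsilon_m\to0$ and $\varepsilon_{m-1}\le2\varepsilon_m$. On
$G_0\cap\{f^*<\delta\}$, no increment of $S_\xi f$ exceeds $\varepsilon_0$, by
(\ref{nostep}). Sorting the increments by size, we get on this event
\[
V_r(S_\xi f)^r\le\sum_{m\ge1}(2\varepsilon_m)^rN_{\varepsilon_m}.
\]
Propositions \ref{chain} and \ref{jump} and Markov's inequality now yield
\[
\PP\bigl(V_r(S_\xi f)>y\bigr)\le\PP(f^*\ge\delta)
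+C_r\|f\|_1\Bigl(\frac1{\delta^2K}+\frac{\delta^{r-2}(\log K)^{r+1}}{y^r}\Bigr).
\]
For $y\le1$, take $\delta=y^{r'}$ and $K=3/\delta$. For $y>1$, take $\delta=2$ and
$K=3y^r$. We obtain
\[
\PP\bigl(V_r(S_\xi f)>y\bigr)\le
C_r\|f\|_1\min(y^{-r'},y^{-r})\,(1+|\log y|)^{r+1}.
\]
This gives restricted weak type $(p,p)$ for all $r'<p<r$. Strong type in the same
range follows by interpolation, as before.
\boite

\section{Carleman's formulas and Wold expansions}
\label{applications}
Let ${\mathcal A}$ be the class of $h\in L^1(\TT)$ for which
$|h|\log^+|h|\,\log^+\log^+\log^+|h|$ is integrable. It contains $L^p(\TT)$ for
every $p>1$. For $s(z)=z$, the next result is Antonov's theorem \cite{Antonov}, and
we use his decomposition.
\begin{theorem}
\label{ae}
Let $s$ and $\Xi$ be as in Theorem \ref{circle}, with $\Xi$ unbounded. If
$h\in{\mathcal A}$, then ${\bf T}_\xi h\to0$ a.e. on $\TT$ as $\xi\to\infty$ in $\Xi$.
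\end{theorem}
{\sl Proof.}
If $h=1/(1-\bar a\zeta)$ with $a\in\DD$, then
${\bf T}_\xi h=\overline{s^\xi(a)}\,h$ tends to $0$ uniformly. If $h$ is a negative
power of $\zeta$, then ${\bf T}_\xi h=0$. These functions span a dense subspace of
$L^2(\TT)$, so Theorem \ref{circle}-(ii) gives the result for $h\in L^2(\TT)$.

Let now $h\in{\mathcal A}$. Put $b_k=2^{2^k}$ and, for $k\ge2$,
$h_k=h\chi_{\{b_{k-1}<|h|\le b_k\}}$. Then
$\sum_k2^k\log k\,\|h_k\|_{L^1(\TT)}<\infty$. Theorem \ref{circle}-(i), applied to
$h_k/b_k$, gives $\ell(\{{\bf T}_*h_k>y\})\le C2^k\|h_k\|_{L^1(\TT)}/y$ for
$k^{-2}\le y\le1$. Hence
\[
\int_\TT\min(1,{\bf T}_*h_k)\,d\ell\le k^{-2}+C2^k\log k\,\|h_k\|_{L^1(\TT)},
\]
and so $\sum_k{\bf T}_*h_k<\infty$ a.e. By Kolmogorov's theorem, each ${\bf T}_\xi$
takes convergence in $L^1$ to convergence in measure. Since $h-\sum_{k>m}h_k$ is
bounded, we get
\[
\limsup_{\xi\to\infty}|{\bf T}_\xi h|\le\sum_{k>m}{\bf T}_*h_k\quad\mbox{a.e.},
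\]
and we let $m\to\infty$.
\boite

We can now answer the questions of section \ref{intro}. Since the constraint in a
bounded extremal problem varies continuously, we allow real exponents in
(\ref{carleman}) and write
\[
f_\xi=\varphi^{-\xi}\,{\bf P}_+\bigl(\varphi^\xi(f\vee0)\bigr).
\]
\begin{theorem}
\label{carl}
Let $I\subset\TT$ be measurable with $0<\ell(I)<1$, and let $\varphi$ be any
quenching function. Let $\xi$ run through a sequence of positive numbers increasing
to infinity.
\begin{itemize}
\item[(i)] If $f\in H^1$ and $0\vee f\in{\mathcal A}$, then $f_\xi\to f$ a.e. on
$\TT$.
\item[(ii)] If $f\in H^1$ and $f_{|_J}\in L^p(J)$, with $1<p<\infty$ and
$\max(p,p')<r<\infty$, then
\[
\bigl\|\sup_\xi|f_\xi-f|\,\bigr\|_{L^p(\TT)}+\|V_r(f_\xi)\|_{L^p(\TT)}
\le C_{p,r}\|f\|_{L^p(J)},
\]
with a constant independent of $I$, $\varphi$ and the sequence. Moreover, for a.e.
$\zeta\in\TT$, the convergence $f_\xi\to f$ is uniform in each Stolz region with
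vertex $\zeta$.
\item[(iii)] If $|\varphi|$ is constant a.e. on $I$, and $f$ is any function on $I$
with $f\vee0\in{\mathcal A}$, then $f_\xi\to f$ a.e. on $I$.
\end{itemize}
\end{theorem}
{\sl Proof.}
For (i) and (ii), take $s=1/\varphi$. We have
$f=\varphi^{-\xi}{\bf P}_+(\varphi^\xi f)$, and $\varphi^\xi=\overline{s^\xi}$ a.e.
on $J$. Hence
\[
f-f_\xi=s^\xi\,{\bf T}_\xi(0\vee f).
\]
Theorem \ref{ae} gives (i), and Theorem \ref{circle} gives the inequality in (ii).

In case (ii), the functions $F_m=\sup_{\xi\ge m}|f-f_\xi|$ therefore decrease to $0$
in $L^p(\TT)$. For $\xi\ge m$, the Poisson integral of $F_m$ dominates $|f-f_\xi|$ in
$\DD$. For each aperture, the nontangential maximal functions of these Poisson
integrals decrease to $0$ in $L^p(\TT)$, hence a.e. This is the asserted uniform
convergence.

For (iii), let $\gamma>1$ be the value of $|\varphi|$ on $I$, and take
$s=\varphi/\gamma$. This function maps $\DD$ into $\DD$ and is unimodular a.e. on
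$I$. Since $\overline{{\bf P}_-q}=\zeta\,{\bf P}_+(\overline{\zeta q})$ for
$q\in L^1(\TT)$, we have a.e. on $I$
\[
|f-f_\xi|=\bigl|{\bf P}_-\bigl(s^\xi(f\vee0)\bigr)\bigr|
=\bigl|{\bf T}_\xi\bigl(\overline{\zeta f}\vee0\bigr)\bigr|,
\]
and Theorem \ref{ae} applies.
\boite

\noindent{\bf Remark:} For $f\in L^2(I)$, the functions $f_\xi$ in (iii) solve the
bounded extremal problem with an $L^2$ constraint on $J$ \cite{BL,BLS}. Thus these
solutions converge to the data a.e. on $I$, whether or not the data are the trace
of a Hardy function.

\medskip
Let now $s$ be a nonconstant inner function. For $h\in H^p$ with $1<p<\infty$, the
functions $a_k={\bf T}_kh-s\,{\bf T}_{k+1}h$ belong to the model space
$H^p\cap s\,\overline{\zeta H^p}$. They are the coefficients of the Wold expansion
of $h$, and
\[
h-\sum_{k<n}a_ks^k=s^n\,{\bf T}_nh.
\]
Theorems \ref{circle} and \ref{ae} therefore give the following.
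\begin{corollary}
For every nonconstant inner function $s$ and every $h\in H^p$ with $1<p<\infty$, the
series $\sum_ka_ks^k$ converges to $h$ a.e. on $\TT$. The supremum of the partial
sums, and their $r$-variation for $r>\max(p,p')$, have $L^p$ norm at most a constant
times $\|h\|_{L^p(\TT)}$. The constant does not depend on $s$.
\end{corollary}

Theorem \ref{wiener} allows the phase to depend on the whole Brownian path. This
covers multivalued functions, and hence the matrix inner functions that occur for
multivariable systems.
\begin{corollary}
\label{matrix}
Let $\Theta$ be a $d\times d$ matrix with entries in $H^\infty$, unitary a.e. on
$\TT$, with $\|\Theta(0)\|<1$. If $h\in L^p(\TT,\CC^d)$ with $1<p<\infty$, then
${\bf P}_+(\Theta^{*n}h)\to0$ a.e., and
\[
\bigl\|\sup_n|{\bf P}_+(\Theta^{*n}h)|\,\bigr\|_{L^p(\TT)}
\le C_{p,d}\|h\|_{L^p(\TT)}.
\]
\end{corollary}
{\sl Proof.}
By the maximum principle, $\|\Theta\|<1$ in $\DD$. Outside a discrete subset of
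$\DD$, the eigenvalues of $\Theta$ are nonzero and locally holomorphic. Start $B$ at
a point $z_0$ outside this set with $|z_0|\le1/2$, and define $\tau_0$ and $\zeta_0$
as in section \ref{statements}. Continuing the eigenvalues along the path gives
bounded holomorphic martingales $\mu_1,\dots,\mu_d$. Their limits at $\tau_0$ are the
eigenvalues of the unitary matrix $\Theta(\zeta_0)$. So each $-i\log\mu_k$ is a phase
with lifetime $\tau_0$.

For bounded $h$, write $(\zeta_0-z_0)h(\zeta_0)=\sum_k\phi_k$. Here $\phi_k$ is the
component in the eigenspace of $\mu_k(\tau_0)$, or $0$ if this eigenvalue occurs
earlier in the list. As in (\ref{transfer}), the variable
$(\zeta_0-z_0){\bf P}_+(\Theta^{*n}h)(\zeta_0)$ is the coordinatewise projection onto
$\HH_0$ of $\sum_k\overline{\mu_k(\tau_0)}^{\,n}\phi_k$. Theorem \ref{wiener}-(ii),
applied to each phase and each coordinate, gives the inequality, which extends to
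$L^p$ by density. Convergence follows as in Theorem \ref{ae}, because
${\bf P}_+(\Theta^{*n}h)=\Theta(a)^{*n}h$ when $h=v/(1-\bar a\zeta)$ with $v\in\CC^d$
and $a\in\DD$.
\boite

We have not determined the growth of the best constant $C_{p,d}$ with $d$. We also
leave open whether Theorem \ref{circle}-(iii) has weak-type substitutes at the
endpoints $p=r'$ and $p=r$.

\end{document}
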